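\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[in]{fullpage}
\numberwithin{equation}{section}\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=\textit{\roman*)}}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
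\newcommand{\sC}{\mathsf C}\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\Gv}{G^\vee}\newcommand{\Tv}{T^\vee}
\newcommand{\Lv}{L^\vee}\newcommand{\Av}{A^\vee}
\newcommand{\GN}{G^\vee_{\mathrm{GN}}}
\newcommand{\pH}{{}^pH}\newcommand{\e}{\varepsilon}
\newcommand{\pa}[2]{\langle#1\mid#2\rangle}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conv}{Conv}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title{The two dual groups of a spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an affine spherical variety for a connected reductive group
$G$. Knop and Schalke constructed a homomorphism $\varphi$ from a
combinatorially defined group $\Gv_X$ to the Langlands dual group $\Gv$.
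Earlier, Gaitsgory and Nadler had obtained a subgroup of $\Gv$ from
perverse sheaves on a space of quasimaps to $X$. We show that, for every
$X$, this subgroup is conjugate to the image of $\varphi$. Along the way
we prove the conjecture of Gaitsgory and Nadler on the simple objects of
their category.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\CC$ and $X$ an affine
spherical $G$-variety. There are two ways of attaching to $X$ a subgroup
of the Langlands dual group $\Gv$.

The first is geometric. Gaitsgory and Nadler \cite{GN10} apply Hecke
functors $\sH_\lambda$ to a basic perverse sheaf $\IC^0$ on a space $Z$ of
quasimaps to $X$. The resulting category $\mathbf Q(Z)$ is the category of
representations of a connected reductive subgroup $\GN\subseteq\Gv$. They
found a maximal torus of $\GN$, but not its roots. The simple objects of
$\mathbf Q(Z)$ are among certain intersection complexes $\IC^\theta$,
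indexed by a monoid $\Gamma^+$, and they conjectured that all of these
occur \cite[Conj.~7.3.2]{GN10}. This would identify the Weyl group of
$\GN$ with the little Weyl group of $X$.

The second is combinatorial. Sakellaridis and Venkatesh defined a group
$\Gv_X$ by a root datum. They showed that it maps onto $\GN$, provided
that $\GN$ obeys five axioms \cite[Thm.~2.2.3]{SV17}. The main theorem of
Knop and Schalke \cite[Thm.~7.7]{KS17} produces, without these axioms, a
homomorphism $\varphi:\Gv_X\to\Gv$ of the predicted shape, called
\emph{adapted}. Knop \cite{Kno19} later proved that it is functorial in
$X$. Neither result relates $\varphi$ to $\GN$. For symmetric varieties,
Chen and Nadler \cite{CN24} proved the conjecture of Gaitsgory and Nadler
by a comparison with real groups, for which the corresponding subgroup had
been computed in \cite{Nad05}. That method needs an involution. To our
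knowledge the general case has remained open.

Here we strengthen the theorem of Knop and Schalke by showing that
\emph{the image of every adapted homomorphism is conjugate to $\GN$}
(Theorem~\ref{thm:main}). We also prove the conjecture of Gaitsgory and
Nadler (Theorem~\ref{thm:all}). Together these give
\begin{equation}\label{eq:intro}
\bigoplus_k\pH^k\big(\sH_\lambda(\IC^0)\big)\cong
\bigoplus_{\theta\in\Gamma^+}\IC^\theta\otimes
\Hom_{\Gv_X}(E_\theta,V_\lambda),
\end{equation}
where $E_\theta$ and $V_\lambda$ are the simple modules of $\Gv_X$ and
$\Gv$ with highest weights $\theta$ and $\lambda$. There is no further
hypothesis on $X$. It may be singular, its generic stabilizer may be
disconnected or non-reductive, and its spherical roots may be of any type.
By passing to affine cones we get a Tannakian description of the image of
$\varphi$ for every weak spherical datum (Corollary~\ref{cor:wss}).

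The main obstacle is that $\sH_\lambda$ need not preserve perversity, so
its summands cannot simply be found by counting dimensions. We first bound
its perverse amplitude (\S\ref{sec:amp}). Then we exhibit large orbits in
the fibers of the convolution map (\S\ref{sec:orb}). Given $\theta$, one
can choose $\lambda$ so that such an orbit contributes to the highest
possible perverse degree, and there a dimension count does detect a
summand (\S\ref{sec:weyl}). This determines each simple root of $\GN$ up
to a factor $2$. The hard Lefschetz theorem removes the factor
(\S\ref{sec:len}), and a rigidity argument identifies the embedding
(\S\ref{sec:adapted}).

The use of orbits through torus fixed points comes from Kiers' proof of
the PRV conjecture \cite{Kie19} (see also \cite{Ric14}), which corresponds
to the case where $X$ is a group. The final reduction to the list of
spherical roots is in the spirit of \cite[\S3]{SV17}.

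\section{Notation}

We follow \cite{KS17}. Fix $T\subseteq B\subseteq G$ with based root datum
$(\Lambda,S,\Lambda^\vee,S^\vee)$, roots $\Phi$, Weyl group $W$, and a
rational $W$-invariant scalar product. For $J\subseteq S$ let $\Phi_J$ and
$W_J$ be the subsystem and the subgroup generated by $J$. For dominant
$\lambda\in\Lambda^\vee$ let $V_\lambda$ be the simple $\Gv$-module of
highest weight $\lambda$.

Throughout, $X$ is an irreducible affine $G$-variety with a dense
$B$-orbit, and $X^\circ$ is its dense $G$-orbit. Write
$\CC[X]=\bigoplus_{\chi\in\Xi^+}M_\chi$ with $M_\chi$ simple of highest
weight $\chi$, and put $\Xi(X):=\ZZ\Xi^+$. Let $P=LU_P$, with
$T\subseteq L$, be the stabilizer of the dense $B$-orbit. Let $S^p$ be the
set of simple roots of $L$, and $\Lv\subseteq\Gv$ the dual Levi subgroup.
The half-sums of the positive roots of $G$ and $L$ are $\rho$ and
$\rho^p$. Some non-zero $B$-semiinvariant in $\CC[X]$ vanishes outside the
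dense $B$-orbit. Its weight $\chi_0\in\Xi^+$ satisfies
\begin{equation}\label{eq:chi0}
\pa{\chi_0}{\alpha^\vee}>0\quad\text{for all }\alpha\in S\setminus S^p.
\end{equation}

Let $\Sigma$ be the set of spherical roots, normalized to be primitive in
$\ZZ S$, and put $\Xi:=\Xi(X)+\ZZ\Sigma$. We recall some facts from
\cite[\S\S5--7 and Prop.~9.4]{KS17}. The lattice $\Xi$ is orthogonal to
$S^p$. The set $\Sigma$ is linearly independent, and distinct elements
have non-positive scalar product. Each $\sigma\in\Sigma$ appears in the
following list, where $|\sigma|$ is its support.
\begin{equation}\label{eq:list}
\begin{array}{llll}
\text{type}&\sigma&\alpha\in|\sigma|\setminus S^p&
\pa\sigma{\alpha^\vee}\\ \hline
\sA_1&\alpha_1&\alpha_1&2\\
\sA_n,\ n\ge2&\alpha_1+\dots+\alpha_n&\alpha_1,\alpha_n&1,1\\
\sB_n,\ n\ge2&\alpha_1+\dots+\alpha_n&
\alpha_1\ (\text{and possibly }\alpha_n)&1\ (0)\\
\sC_n,\ n\ge3&\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n&\alpha_2&1\\
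\sC_n',\ n\ge3&\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n&
\alpha_1,\alpha_2&0,1\\
\sF_4&\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4&\alpha_4&1\\
\sG_2&2\alpha_1+\alpha_2&\alpha_1&1\\
\sG_2'&\alpha_1+\alpha_2&\alpha_1,\alpha_2&-1,1\\ \hline
\sD_2&\alpha_1+\alpha_2&\alpha_1,\alpha_2&2,2\\
\sD_n,\ n\ge3&2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n&
\alpha_1&2\\
\sB_3'&\alpha_1+2\alpha_2+3\alpha_3&\alpha_3&2
\end{array}
\end{equation}
In the upper part, $\sigma$ is a root of minimal length in
$\Phi_{|\sigma|}$, and $\sigma^\wedge$ denotes the set consisting of its
coroot. In the lower part, $\sigma=\gamma_1+\gamma_2$ for a unique pair of
strongly orthogonal positive roots such that $\gamma_1^\vee-\gamma_2^\vee$
is a difference of simple coroots. Then
$\sigma^\wedge:=\{\gamma_1^\vee,\gamma_2^\vee\}$. On $\Xi$, every element
of $\sigma^\wedge$ restricts to
$\sigma^\vee:=2(\cdot,\sigma)/(\sigma,\sigma)$. The reflection $s_\sigma$
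of $\Xi$ is induced by an involution $n_\sigma\in W_{|\sigma|}$.

The group $\Gv_X$ has based root datum $(\Xi^\vee,\Sigma^\vee,\Xi,\Sigma)$
and maximal torus $\Av$. The inclusion $\Xi\subseteq\Lambda$ gives
$\eta:\Av\to\Tv$. The union of the sets $\sigma^\wedge$ is the set of
simple roots of a reductive subgroup $G_X^\wedge\supseteq\Tv$ of $\Gv$. A
homomorphism $\Gv_X\to\Gv$ is \emph{adapted} if it extends $\eta$ and
takes values in $G_X^\wedge$.

\begin{theorem}[{\cite[Thms.~7.7, 7.10]{KS17}}]\label{thm:KS}
Adapted homomorphisms exist, and any two are conjugate under $\Tv$.
\end{theorem}

For $\mu\in\Lambda^\vee$ let $\bar\mu$ be its restriction to $\Xi$. These
restrictions form the character group $\Gamma$ of $\eta(\Av)$. Put
\[
\Gamma^+:=\{\theta\in\Gamma\mid\pa\sigma\theta\ge0
\text{ for all }\sigma\in\Sigma\}.
\]
We write $\kappa\preceq\theta$ if $\pa\chi\kappa\le\pa\chi\theta$ for all
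$\chi\in\Xi^+$. Finally, put
\begin{equation}
a(\mu):=\max_{w\in W}\pa{2w\rho^p}\mu,\qquad
b(\mu):=\sum_{\beta\in\Phi_{S^p}^+}|\pa\beta\mu|.
\end{equation}
The function $a$ is convex and $W$-invariant. It is even because
$-\rho^p\in W\rho^p$.

\section{The group of Gaitsgory and Nadler}

Put $\cO:=\CC[[t]]$, $\cK:=\CC((t))$ and $\Gr:=G(\cK)/G(\cO)$. For
dominant $\lambda$, the $G(\cO)$-orbit $\Gr^\lambda$ of $t^\lambda$ has
dimension $\pa{2\rho}\lambda$. If $V$ is a vector space and
$0\ne v\in V(\cK)$, then $\ord v$ is the largest $m$ with
$v\in t^mV(\cO)$.

Each $\chi\in\Xi^+$ gives a $G$-morphism $u_\chi:X\to M_\chi^*$. A loop
$x\in X^\circ(\cK)$ has \emph{type $\theta$} if
$\ord u_\chi(x)=-\pa\chi\theta$ for all $\chi\in\Xi^+$. We use the local
structure theorem and the Cartan decomposition (\cite{BLV86},
\cite{LV83}, \cite[Thm.~8.2.9]{GN10}) in the following form. The dense
$B$-orbit contains a point $x_0$, with stabilizer $H\subseteq G$, such
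that:
\begin{itemize}
\item $L_0:=P\cap H$ is the common kernel in $L$ of the characters in
$\Xi(X)$.
\item If $\bar\mu\in\Gamma^+$, then the loops of type $\bar\mu$ form the
single orbit $G(\cO)t^\mu x_0$.
\end{itemize}
Choose a complement $\fa$ to $\fl_0$ in $\fl$ which is central in $\fl$.
Put $\fq:=\fa\oplus\fu_P$ and $\fh_0:=\fl_0\oplus\fu_P^-$. Then $\fq$ is
an ideal of $\mathfrak p$ and
\begin{equation}\label{eq:split}
\fg=\fh\oplus\fq=\fh_0\oplus\fq.
\end{equation}

Fix a smooth connected projective curve $C$. The ind-stack $Z$ of
\emph{quasimaps} classifies triples $z=(c,\cP,s)$. Here $c\in C$, $\cP$ is
a $G$-bundle on $C$, and $s$ is a section of $\cP\times^GX$ over
$C\setminus c$ which generically lands in $X^\circ$. Generically, $s$
reduces $\cP$ to $H$. One calls $z$ \emph{untwisted} if the induced
$\pi_0(H)$-bundle is trivial. The locally closed stratum $Z^\theta$
consists of the untwisted $z$ for which $s$ lands in $X^\circ$ on all of
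$C\setminus c$ and has type $\theta$ at $c$. Let $\IC^\theta$ be the
intersection complex of its closure. The stratum $Z^0$ is non-empty and
smooth, since $C\times\mathrm{Bun}_{H^\circ}$ is an \'etale cover of it.

A \emph{modification} is a pair $(z,z')$ with the same point $c$, together
with an isomorphism of $z$ and $z'$ over $C\setminus c$. After
trivializing both bundles on the formal disc at $c$, it yields loops
$x,x'$ and an element $g\in G(\cK)$ with $x=gx'$. Let $\cH^\lambda$ be the
stack of modifications with $gG(\cO)\in\Gr^\lambda$. Let
$p,p':\overline{\cH}{}^\lambda\to Z$ send $(z,z')$ to $z$ and $z'$. These
maps are locally trivial in the smooth topology. Their fibers are
$\overline{\Gr}{}^\lambda$ and $\overline{\Gr}{}^{-w_0\lambda}$, with
coordinates $gG(\cO)$ and $g^{-1}G(\cO)$. The Hecke functor is
$\sH_\lambda(\cF):=p_!\widetilde\cF$, where $\widetilde\cF$ is the twisted
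product of $\cF$ with the intersection complex of the fibers of $p'$. Put
\[
\Conv(V_\lambda):=\bigoplus_k\pH^k\big(\sH_\lambda(\IC^0)\big).
\]
The category $\mathbf Q(Z)$ consists of the subquotients of sums of these
sheaves. In \cite{GN10} all of them carry an additional equivariant
structure. Its only effect for us is that $\IC^\theta$ counts as a simple
object even if $Z^\theta$ is reducible.

The following is all that we need from \cite{GN10} (Theorems
1.2.1--1.2.3 and \S\S4--7) and its companion \cite{GN09}.

\begin{theorem}[Gaitsgory--Nadler]\label{thm:GN}\
\begin{enumerate}
\item The category $\mathbf Q(Z)$ is semisimple. Each simple object is of
the form $\IC^\theta$ with $\theta\in\Gamma^+$.
\item There is a connected reductive subgroup $\GN\subseteq\Gv$ with
maximal torus $\eta(\Av)$ and an equivalence
$\mathbf Q(Z)\simeq\mathrm{Rep}\,\GN$ which sends $\Conv(V_\lambda)$ to
the restriction of $V_\lambda$.
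\item Let $\IC^\theta\in\mathbf Q(Z)$ correspond to the module $E_\theta$.
Then $\theta$ is a weight of $E_\theta$. If $\kappa$ is any weight of
$E_\theta$, then the sheaf $\IC^\kappa$ of the horospherical variety
$X_0=\operatorname{Spec}\operatorname{gr}\CC[X]$ is a constituent of the
nearby cycles of $\IC^\theta$ for the Rees degeneration of $X$ to $X_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Other conventions for types and Hecke functors change $\GN$ by a
conjugation or by a Chevalley involution. This does not affect our
results, since a Chevalley involution which inverts $\Tv$ permutes the
images of the adapted homomorphisms.
\end{remark}

After adding an element of $\Xi^+$ to $\chi_0$, we may assume that
$\chi_0$ is a regular cocharacter of $\GN$. We use it to define the
positive roots of $\GN$.

\begin{lemma}\label{lem:order}
If $Z^\kappa$ meets the closure of $Z^\theta$, then $\kappa\preceq\theta$.
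If $\IC^\theta\in\mathbf Q(Z)$, then $\theta$ is the highest weight of
$E_\theta$.
\end{lemma}

\begin{proof}
It is a closed condition that $u_\chi\circ s$ has a pole of order at most
$\pa\chi\theta$ at $c$. This gives the first claim. After rescaling,
$u_\chi$ extends to the Rees family and restricts to the corresponding map
of $X_0$. So the same argument gives $\kappa\preceq\theta$ for all weights
$\kappa$ of $E_\theta$. Thus $\chi_0$ attains its maximum on these weights
at $\theta$.
\end{proof}

Our arguments are local on $Z$ in the smooth topology. We therefore
tacitly replace $Z$ by a smooth chart of finite type of a closed algebraic
substack containing the supports in question. We choose the chart so that
it meets the stratum under discussion and trivializes $p$. Then $p$ is a
projective morphism of schemes.

Let $m(\lambda,\theta)$ be the multiplicity of $\IC^\theta$ in
$\Conv(V_\lambda)$. For every irreducible component $F$ of $Z^\theta$, it
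equals the multiplicity of the simple perverse sheaf $\IC_{\overline F}$.

\section{The amplitude of Hecke functors}\label{sec:amp}

Let $V$ be a $G$-module and $v_0\in V$ an $H$-eigenvector. It defines a
$G$-morphism $X^\circ\to\mathbb P(V)$. Hence a quasimap $z$ determines a
line subbundle of $\cP\times^GV$, first generically and then on all of
$C$. Let $\deg z$ be its degree. This function is constructible, because
the subbundle over the generic point of an irreducible family spreads out
to an open subset. On $Z^0$ it is locally constant.

Consider a modification with $x=gx'$, and let $v\in V(\cK)$ span the line
attached to $x$. Then $v':=g^{-1}v$ spans the line attached to $x'$. With
$\delta_v(g):=\ord v-\ord g^{-1}v$ we get
\begin{equation}\label{eq:deg}
\deg z-\deg z'=\delta_v(g)=-\delta_{v'}(g^{-1}).
\end{equation}

\begin{lemma}\label{lem:eigen}
There is a simple $G$-module $V$ which contains an $H$-eigenvector and
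whose highest weight $\omega$ satisfies $2\rho-\omega\in W\cdot2\rho^p$.
\end{lemma}

\begin{proof}
Let $n=\dim X$. The line $\bigwedge^n\fq\subseteq\bigwedge^n\fg$ is
$P$-stable of weight $2\rho-2\rho^p$. Let $V$ be the dual of the simple
module which it generates. By \eqref{eq:split}, the projection
$\bigwedge^n\fg\to\bigwedge^n(\fg/\fh)$ is non-zero on this line. So it
defines an $H$-eigenvector in $V$. Finally,
$2\rho-\omega=-2w_0\rho^p\in W\cdot2\rho^p$.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $V$ be as in Lemma~\ref{lem:eigen}, let $0\ne v\in V(\cK)$, and let
$d\in\ZZ$. Then
\[
2\dim\{g\in\overline{\Gr}{}^\lambda\mid\delta_v(g)\le d\}
\le\pa{2\rho}\lambda+a(\lambda)+d.
\]
\end{lemma}

\begin{proof}
We may scale $v$ and translate it by $G$. Since $V$ is simple, we may
therefore assume that $v\in V(\cO)$ and that its component of weight
$\omega$ is a constant vector $v_+\ne0$. Let $\nu$ be a strictly dominant
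coweight. Then $v_\e:=\e^{\pa\omega\nu}\nu(\e)^{-1}v$ is polynomial in
$\e$, with value $v_+$ at $\e=0$. The set
\[
\{(\e,g)\in\mathbb A^1\times\overline{\Gr}{}^\lambda\mid
g^{-1}v_\e\in t^{-d}V(\cO)\}
\]
is proper over $\mathbb A^1$. Its fibers over $\e\ne0$ are translates of
the set in question. By semicontinuity of the fiber dimension, we may
assume $v=v_+$.

Let $U$ be the unipotent radical of $B$. On the orbit $U(\cK)t^\mu$ the
function $\delta_{v_+}$ equals $\pa\omega\mu$. By
\cite[Thm.~3.2]{MV07}, this orbit meets $\overline{\Gr}{}^\lambda$ only if
$\mu$ lies in the convex hull of $W\lambda$, and then in dimension at most
$\pa\rho{\lambda+\mu}$. For such $\mu$ with $\pa\omega\mu\le d$ we have
$\pa{2\rho}\mu=\pa\omega\mu+\pa{2\rho-\omega}\mu\le d+a(\lambda)$.
\end{proof}

\begin{theorem}\label{thm:amp}
If $\cF$ is a perverse sheaf on $Z$, then $\pH^k(\sH_\lambda(\cF))=0$ for
$k>a(\lambda)$.
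\end{theorem}

\begin{proof}
Define $\deg$ by means of Lemma~\ref{lem:eigen}. Cut the support of
$\widetilde\cF$ into locally closed pieces $R$, each contained in one
$\cH^{\lambda'}$ with $\lambda'\le\lambda$, on which $\deg z-\deg z'$ is a
constant $d$. It suffices to bound the contribution of each piece.

Put $\ell:=\pa{2\rho}{\lambda'}$. Let $f$ and $e$ be the maximal fiber
dimensions of $p|_R$ and $p'|_R$. We have
$a(-w_0\lambda')=a(\lambda')\le a(\lambda)$. So \eqref{eq:deg} and
Lemma~\ref{lem:dim} give
\[
2f\le\ell+a(\lambda)+d,\qquad2e\le\ell+a(\lambda)-d.
\]
The restriction of $\widetilde\cF$ to $R$ is an iterated extension of
complexes $(p'|_R)^*\cF[j]$ with $j\ge\ell$. The functors $(p'|_R)^*$ and
$(p|_R)_!$ raise perverse degrees by at most $e$ and $f$, respectively
\cite[4.2.4]{BBD82}. So $R$ contributes only to degrees at most
$e+f-\ell\le a(\lambda)$.
\end{proof}

\section{Orbits in convolution fibers}\label{sec:orb}

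In this section $\mu$ is a coweight with $\theta:=\bar\mu\in\Gamma^+$, and
$\lambda$ is the dominant element of $W\mu$. Let
$K_\mu\subseteq G(\cO)$ be the stabilizer of $t^\mu x_0$. The next lemma
is related to the description of the valuation cone by Brion and Pauer
\cite{BP87}.

\begin{lemma}\label{lem:orbits}
Let $e$ and $f$ be the dimensions of the orbits $H(\cO)t^{-\mu}$ and
$K_\mu t^\mu$ in $\Gr$. Then $e+f=\pa{2\rho}\lambda+b(\mu)$.
\end{lemma}

\begin{proof}
We let $t^\mu$ act on $\fg(\cK)$ by the adjoint action. The Lie algebra of
$K_\mu$ is $\fk:=\fg(\cO)\cap t^\mu\fh(\cK)$. We claim that
\begin{equation}\label{eq:integral}
\fg(\cO)=\fk\oplus\fq(\cO).
\end{equation}
Let $\chi_1,\dots,\chi_r$ generate $\Xi^+$. Put
$M:=\bigoplus_iM_{\chi_i}^*$ and
\[
y:=\big(t^{\pa{\chi_i}\mu}u_{\chi_i}(t^\mu x_0)\big)_i.
\]
Since $t^\mu x_0$ has type $\bar\mu$, we have $y\in M(\cO)$. The lowest
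weight component of $y_i$ is that of $u_{\chi_i}(x_0)$. It is a constant
vector $y_i^-$, and it is non-zero because $Bx_0$ is dense.

The map $\fq\to M$, $\xi\mapsto\xi y(0)$, is injective. Indeed, let $\xi$
be in the kernel. The lowest weight components show that all $\chi_i$
vanish on the $\fa$-component of $\xi$. Hence $\xi\in\fu_P$. If
$\xi\ne0$, let $\beta$ be a root of minimal height occurring in $\xi$.
Then $\fg_\beta$ kills all $y_i^-$. So $\beta^\vee$ vanishes on all
$\chi_i$, contrary to \eqref{eq:chi0}.

It follows that every $\xi\in\fq(\cK)$ with $\xi y\in M(\cO)$ lies in
$\fq(\cO)$. By \eqref{eq:split}, any $\zeta\in\fg(\cO)$ is uniquely of the
form $\zeta'+\xi$ with $\zeta'\in t^\mu\fh(\cK)$ and $\xi\in\fq(\cK)$.
Since $\zeta'y=0$, we get $\xi y=\zeta y\in M(\cO)$. This proves
\eqref{eq:integral}.

The two groups act on their orbits through algebraic quotients, so $e$ and
$f$ can be computed on Lie algebras. With the lattices $N:=\fh(\cO)$ and
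$N':=t^{-\mu}\fk$ in $\fh(\cK)$ we obtain
\[
e=\dim N/(N\cap N'),\qquad f=\dim N'/(N\cap N').
\]
The projection $\fg\to\fh_0$ along $\fq$ is $T$-equivariant and maps $\fh$
isomorphically onto $\fh_0$. By \eqref{eq:integral} it sends $N$ and $N'$
to $\fh_0(\cO)$ and $t^{-\mu}\fh_0(\cO)$. Hence $e+f$ is the sum of
$|\pa\beta\mu|$ over the roots $\beta$ of $\fh_0$. These are all negative
roots together with $\Phi_{S^p}^+$.
\end{proof}

We combine this with a standard argument on weights.

\begin{lemma}\label{lem:summand}
Let $p:Y\to Y'$ be a projective morphism with $Y$ irreducible. Let $D$ be
an irreducible locally closed subvariety of codimension $r$ in the smooth
locus of $Y$. Assume that the non-empty fibers of $p|_D$ have dimension at
least $r+b$, where $b\ge0$. Put $F:=\overline{p(D)}$.

Then $p_!\IC_Y$ has a summand $\cF[-k]$, with $\cF$ simple perverse, such
that $F\subseteq\supp\cF$ and $k\ge b$. If $F\ne\supp\cF$, then $k>b$.
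Moreover, $\cF$ occurs at least $k+1$ times in
$\bigoplus_i\pH^i(p_!\IC_Y)$.
\end{lemma}

\begin{proof}
Put $n:=\dim Y$ and $\mathcal I:=\IC_Y[-n]$. Let $Y_z$ be the fiber over a
general point $z\in F$. Let $Y_z^\circ$ be its intersection with the
smooth locus of $Y$, and put $f:=\dim Y_z^\circ$. Consider the exact
sequence
\[
H^{2f-1}(Y_z\setminus Y_z^\circ,\mathcal I)\to
H_c^{2f}(Y_z^\circ,\CC)\to H^{2f}(Y_z,\mathcal I).
\]
Since $\mathcal I$ is pure of weight $0$ and $Y_z\setminus Y_z^\circ$ is
complete, the first term has weights at most $2f-1$ \cite{Sai90}. The
second term is non-zero and pure of weight $2f$. So the third term is
non-zero. Thus $p_!\IC_Y$ has a non-zero stalk in degree $j:=2f-n$ at the
general point of $F$. Adding the inequalities $f\ge r+b$ and
$f\ge n-r-\dim F$ gives $j\ge b-\dim F$.

By the decomposition theorem, some summand $\cF[-k]$ with $\cF$ simple
accounts for this stalk. Then $F\subseteq\supp\cF$. The support conditions
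give $j-k\le-\dim F$, with strict inequality unless $F=\supp\cF$. This
proves the bounds on $k$. By the relative hard Lefschetz theorem
\cite[6.2.10]{BBD82}, $\cF$ occurs in each of the perverse degrees
$k,k-2,\dots,-k$.
\end{proof}

Let $Y_\lambda\subseteq\overline{\cH}{}^\lambda$ be the preimage under
$p'$ of the closure of $Z^0$. Its subset
$Y_\lambda^\circ:=\cH^\lambda\cap p'^{-1}(Z^0)$ is smooth, open and dense.
We have
\begin{equation}\label{eq:components}
\sH_\lambda(\IC^0)=\bigoplus_Yp_!\IC_Y,
\end{equation}
where $Y$ runs through the irreducible components of $Y_\lambda$.

Let $\cC^\mu\subseteq Y_\lambda^\circ$ consist of the modifications which,
in suitable trivializations, have $x'=x_0$ and $g=t^\mu$. Via $p'$, it is
the bundle over $Z^0$ with fiber $H(\cO)t^{-\mu}$. So it is smooth and
locally closed, of codimension $\pa{2\rho}\lambda-e$. By the Cartan
decomposition, $p$ maps $\cC^\mu$ onto $Z^\theta$, and the fibers are
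copies of $K_\mu t^\mu$. In particular, $Z^\theta$ is non-empty, and each
of its irreducible components is dominated by a component of $\cC^\mu$.

\begin{proposition}\label{prop:summand}
Let $F$ be an irreducible component of $Z^\theta$. Let $D$ be a component
of $\cC^\mu$ dominating $F$, and $Y$ the irreducible component of
$Y_\lambda$ containing $D$. Then one of the following holds.
\begin{enumerate}
\item\label{it:good} The sheaf $\IC_{\overline F}$ occurs at least
$b(\mu)+1$ times in $\bigoplus_i\pH^i(p_!\IC_Y)$.
\item\label{it:bad} There is $\kappa\succeq\theta$, $\kappa\ne\theta$,
with $m(\lambda,\kappa)\ge b(\mu)+2$, and
$\pH^k(\sH_\lambda(\IC^0))\ne0$ for some $k>b(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:orbits} we can apply Lemma~\ref{lem:summand} with
$b=b(\mu)$. By Theorem~\ref{thm:GN}, the resulting sheaf $\cF$ is
$\IC_{\overline{F'}}$ for a component $F'$ of some $Z^\kappa$. We have
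$F\subseteq\overline{F'}$. If $\kappa=\theta$, then $F'=F$ and
\ref{it:good} holds. Otherwise $\overline{F'}\ne\overline F$, and
\ref{it:bad} holds by Lemma~\ref{lem:order}.
\end{proof}

\section{The Weyl group}\label{sec:weyl}

We can now prove the conjecture of Gaitsgory and Nadler.

\begin{theorem}\label{thm:all}
The sheaf $\IC^\theta$ belongs to $\mathbf Q(Z)$ for every
$\theta\in\Gamma^+$.
\end{theorem}

\begin{proof}
Choose $\mu_0$ with $\bar\mu_0=\theta$. Under the scalar product, some
positive multiple of $\rho^p$ corresponds to an element $\nu$ of the
coroot lattice of $L$. Then $\bar\nu=0$. For $w\in W$, the Cauchy--Schwarz
inequality gives $\pa{\rho^p-w\rho^p}\nu>0$ unless $w\rho^p=\rho^p$. So
for large $N$, the coweight $\mu:=\mu_0+N\nu$ satisfies
\[
\bar\mu=\theta,\qquad a(\mu)=\pa{2\rho^p}\mu\le b(\mu).
\]
Apply Proposition~\ref{prop:summand} to $\mu$. Case \ref{it:bad} is
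excluded by Theorem~\ref{thm:amp}. Hence $m(\lambda,\theta)>0$.
\end{proof}

\begin{corollary}\label{cor:weyl}
There are numbers $k_\sigma\in\{1,2\}$ such that $\GN$ has simple coroots
$k_\sigma\sigma$ and simple roots $\sigma^\vee/k_\sigma$, for
$\sigma\in\Sigma$. In particular, its Weyl group is the little Weyl group
of $X$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:all} and Lemma~\ref{lem:order}, the dominant weights
of $\GN$ are exactly the elements of $\Gamma^+$. Since $\Sigma$ is
linearly independent, the simple coroots are $k_\sigma\sigma$ with
$k_\sigma>0$. The scalar product extends to an invariant form on
$\fg^\vee$. Therefore the corresponding roots are $\sigma^\vee/k_\sigma$.

A coroot of $\GN$ extends to a homomorphism $\mathrm{SL}(2)\to\Gv$. So it
lies in the coroot lattice $\ZZ S$ of $\Gv$. As $\sigma$ is primitive in
$\ZZ S$, we get $k_\sigma\in\ZZ$. On the other hand,
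$\sigma^\vee/k_\sigma\in\Gamma$ takes an integral value on $\sigma$. So
$2/k_\sigma\in\ZZ$.
\end{proof}

\section{The lengths of the roots}\label{sec:len}

We are going to show that all $k_\sigma$ equal $1$.

\begin{lemma}\label{lem:support}
Let $\sigma\in\Sigma$ and $\beta\in\Phi$. If $\bar\beta^\vee$ is a
positive multiple of $\sigma^\vee$, then $\beta\in\Phi_{|\sigma|}^+$.
\end{lemma}

\begin{proof}
By \eqref{eq:chi0} we have $\pa{\chi_0}{\sigma^\vee}>0$. Hence
$\beta^\vee$ is positive on $\chi_0$ and negative on
$n_\sigma\chi_0=s_\sigma\chi_0$. So $\beta$ is a positive root which
$n_\sigma\in W_{|\sigma|}$ makes negative.
\end{proof}

In the next two lemmas we assume $k_\sigma=2$. Put
$\tau:=\frac12\sigma^\vee$ and $J:=|\sigma|\cup S^p$. Every element of
$S^p\setminus|\sigma|$ is orthogonal to $\sigma$, hence to all of
$|\sigma|$.

\begin{lemma}\label{lem:four}
The type of $\sigma$ in \eqref{eq:list} is $\sA_n$ with $n\ge2$, $\sC_n$,
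$\sF_4$ or $\sG_2$. Moreover, $\bar\alpha^\vee=\tau$ for all
$\alpha\in J\setminus S^p$.
\end{lemma}

\begin{proof}
The root $\tau$ of $\GN$ is a weight of $\fg^\vee$. So
$\tau=\bar\beta^\vee$ for some $\beta$, which lies in $\Phi_{|\sigma|}^+$
by Lemma~\ref{lem:support}. Then $\pa\sigma{\beta^\vee}=1$. By parity,
this excludes type $\sA_1$ and the lower part of \eqref{eq:list}.

In type $\sB_n$, Lemma~\ref{lem:support} places the
$\mathfrak{sl}_2$-triple of $\tau$ in the subalgebra $\mathfrak{sp}(2n)$
belonging to $|\sigma|$. Its semisimple element $2\sigma$ has eigenvalues
$2,0,\dots,0,-2$ on $\CC^{2n}$. So the three-dimensional simple module
occurs exactly once in a symplectic module, which is impossible.

In types $\sC_n'$ and $\sG_2'$, evaluation on $\chi_0$ and $\sigma$ shows
that $\bar\alpha_1^\vee$ and $\bar\alpha_2^\vee$ are linearly independent.
The coefficient of $\alpha_1^\vee$ in the coroot of $\sigma$ is $1$. So
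its coefficient in $\beta^\vee$ would be $\frac12$, which is impossible.

In the remaining types, $\pa\sigma{\beta^\vee}=1$ forces
$\tau=\bar\beta^\vee=\bar\alpha^\vee$ for some $\alpha\in J\setminus S^p$.
There is a second such $\alpha$ only in type $\sA_n$, and there
$\bar\alpha_1^\vee+\bar\alpha_n^\vee=\sigma^\vee=2\tau$.
\end{proof}

We need some standard facts on divisors; see \cite[\S\S1--2]{Lun01} or
\cite[\S30]{Tim11}. Each $B$-stable prime divisor $\Delta$ of the
normalization of $X$ defines a linear form $v_\Delta$ on $\Xi\otimes\QQ$,
the order of vanishing of $B$-semiinvariants. The inequalities
$v_\Delta\ge0$ cut out the cone $\QQ_{\ge0}\Xi^+$. A simple root $\alpha$
\emph{moves} $\Delta$ if its minimal parabolic subgroup does not stabilize
$\Delta$. Then:
\begin{itemize}
\item[(D1)] Each $v_\Delta$ is a positive multiple of some
$\bar\alpha^\vee$ with $\alpha\in S$, or it is non-positive on
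$\Sigma\setminus S$.
\item[(D2)] Each $\alpha\in S\setminus S^p$ moves some $\Delta$. If
distinct simple roots $\alpha,\alpha'$ move the same $\Delta$, then either
both lie in $\Sigma$, or they are orthogonal and
$\alpha+\alpha'\in\Sigma$.
\end{itemize}

\begin{lemma}\label{lem:colors}\
\begin{enumerate}
\item\label{it:chiJ} There is $\chi_J\in\QQ_{\ge0}\Xi^+$ which vanishes on
$J^\vee$ and is positive on the other simple coroots.
\item\label{it:omega} If $\sigma$ is of type $\sA_n$, then there is a
simple $G$-module with an $H$-eigenvector whose lowest weight $-\omega$
satisfies $\pa\omega{\alpha_1^\vee-\alpha_n^\vee}\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:chiJ} Put $\chi_J:=\chi_0-\pa{\chi_0}\tau\sigma$. It vanishes on
$J^\vee$ by Lemma~\ref{lem:four}. For $\alpha\notin J$ we have
$\pa\sigma{\alpha^\vee}\le0$, so $\pa{\chi_J}{\alpha^\vee}>0$. In
particular $\chi_J$ is dominant. Since $\sigma\notin S$, both cases of
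(D1) give $v_\Delta(\chi_J)\ge0$.

\ref{it:omega} Let $\Delta$ be moved by $\alpha_1$. Then $\Delta$ is not
$G$-stable, so it meets $X^\circ$. Both $\alpha_1$ and
$\alpha_1+\alpha_n$ have positive scalar product with $\sigma$. So (D2)
shows that $\alpha_n$ does not move $\Delta$. A multiple of
$\Delta\cap X^\circ$ is the divisor of a $B$-semiinvariant section of a
$G$-linearized line bundle on $X^\circ$. The weight $\omega$ of this
section is positive on $\alpha_1^\vee$ and zero on $\alpha_n^\vee$. The
section generates a simple module, and evaluation at $x_0$ is an
$H$-eigenvector in its dual.
\end{proof}

\begin{theorem}\label{thm:roots}
The simple roots of $\GN$ are the $\sigma^\vee$ and its simple coroots are
the $\sigma$, for $\sigma\in\Sigma$.
\end{theorem}

\begin{proof}
Suppose $k_\sigma=2$. We derive incompatible bounds for one multiplicity.

Let $\gamma$ be the highest root of $\Phi_{|\sigma|}$. Choose a coweight
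$\zeta$ which vanishes on $J$ and makes $\lambda:=\zeta+\gamma^\vee$
dominant. Put $\theta:=\bar\lambda-\tau$. Then $\theta\in\Gamma^+$,
because $\pa\sigma\lambda\ge1$ and because $\tau$ is non-positive on
$\Sigma\setminus\{\sigma\}$.

Let $d_0$ and $d_1$ be the dimensions of the $\eta(\Av)$-weight spaces of
$V_\lambda$ for $\bar\lambda$ and $\theta$. Pairing with $\chi_J$ shows
that these spaces only involve $\Tv$-weights in $\lambda-\ZZ_{\ge0}J^\vee$.
So $d_0$ and $d_1$ can be computed in the simple module of highest weight
$\gamma^\vee$ for the Lie algebra with roots $\Phi_{|\sigma|}^\vee$. They
are the multiplicities of the two largest eigenvalues of $\sigma$. This
module is the adjoint one in type $\sA_n$. In the other types it has
dimension $2n+1$, $26$ and $7$. In Bourbaki's coordinates we find:
\begin{equation}\label{eq:numbers}
\begin{array}{lllllll}
&\sigma&\gamma&d_0&d_1&\gamma'&b\\ \hline
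\sA_n&\e_1-\e_{n+1}&\e_1-\e_{n+1}&1&2n-2&
\gamma-\alpha_1,\ \gamma-\alpha_n&n-2\\
\sC_n&\e_1+\e_2&2\e_1&2&2n-3&2\e_3&2n-4\\
\sF_4&\e_1&\e_1+\e_2&6&14&\e_2+\e_3&8\\
\sG_2&2\alpha_1+\alpha_2&3\alpha_1+2\alpha_2&2&3&\alpha_2&2
\end{array}
\end{equation}
Each listed root $\gamma'$ is conjugate to $\gamma$ under $W_{|\sigma|}$.
So $\mu:=\zeta+(\gamma')^\vee$ lies in $W\lambda$. It satisfies
$\bar\mu=\theta$ by Lemma~\ref{lem:four}, and $b=b(\mu)$ is given in the
last column.

\emph{The upper bound.} All vectors of weight $\bar\lambda$ in $V_\lambda$
are highest weight vectors for $\GN$. Hence $m(\lambda,\bar\lambda)=d_0$.
Since $\tau$ is a simple root of $\GN$ and its coroot $2\sigma$ is
positive on $\bar\lambda$, the module $E_{\bar\lambda}$ has the weight
$\theta$. Therefore
\begin{equation}\label{eq:upper}
m(\lambda,\theta)\le d_1-d_0.
\end{equation}

\emph{The lower bound.} Apply Proposition~\ref{prop:summand} to $\mu$, and
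suppose that case \ref{it:bad} occurs. Then $\kappa$ is a weight of
$V_\lambda$, so $\kappa=\bar\lambda-\sum n_\alpha\bar\alpha^\vee$ with
$n_\alpha\in\ZZ_{\ge0}$. Evaluating $\theta\preceq\kappa$ on $\chi_J$
gives $n_\alpha=0$ for $\alpha\notin J$. Thus $\kappa=\bar\lambda-i\tau$
with $i\in\ZZ_{\ge0}$. Evaluating on $\chi_0$ gives $i\le1$. Since
$\kappa\ne\theta$, we get $\kappa=\bar\lambda$ and hence $d_0\ge b+2$.
This contradicts \eqref{eq:numbers}.

So case \ref{it:good} holds, and $m(\lambda,\theta)\ge b+1$. In types
$\sC_n$, $\sF_4$ and $\sG_2$ this contradicts \eqref{eq:upper}.

In type $\sA_n$ we use both coweights $\mu_1=\lambda-\alpha_1^\vee$ and
$\mu_2=\lambda-\alpha_n^\vee$, with the same component $F$. We obtain
$D_i\subseteq\cC^{\mu_i}$ and components $Y_i\supseteq D_i$ of
$Y_\lambda$. We claim that $Y_1\ne Y_2$.

Define $\deg$ by means of the eigenvector $v_0$ of
Lemma~\ref{lem:colors}\,\ref{it:omega}. Its lowest weight component is
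non-zero, since $BH$ is dense in $G$. The cocharacter
$\mu_2-\mu_1=\alpha_1^\vee-\alpha_n^\vee$ vanishes on $\Xi$, so it takes
values in $H$. Hence $t^{\mu_2-\mu_1}v_0=t^jv_0$ with
$j=-\pa\omega{\alpha_1^\vee-\alpha_n^\vee}\ne0$. For general $z\in F$
there are points $(z,z_i')\in D_i$. By \eqref{eq:deg},
\[
\deg z_1'-\deg z_2'=\ord t^{\mu_2}v_0-\ord t^{\mu_1}v_0=j\ne0.
\]
But $\deg\circ p'$ is constant on each irreducible set
$Y_i\cap Y_\lambda^\circ$. This proves the claim.

Now \eqref{eq:components} gives $m(\lambda,\theta)\ge2(b+1)=2n-2$, while
\eqref{eq:upper} gives $m(\lambda,\theta)\le2n-3$.
\end{proof}

\section{Adapted homomorphisms}\label{sec:adapted}

It remains to compare two embeddings which agree on a maximal torus.

\begin{proposition}\label{prop:rigid}
Let $\varphi:\Gv_X\to\Gv$ be adapted. Then every homomorphism
$\varphi':\Gv_X\to\Gv$ which extends $\eta$ is conjugate to $\varphi$
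under $\Lv$.
\end{proposition}

\begin{proof}
Let $e_\sigma,f_\sigma$ be Chevalley generators of $\fg_X^\vee$ with
$[e_\sigma,f_\sigma]=\sigma$. Let $\Sigma'\subseteq\Sigma$ consist of the
roots of type $\sD_n$ with $n\ge3$ or $\sB_3'$. There are $c_\sigma>0$
such that $h:=\sum_{\sigma\in\Sigma'}c_\sigma\sigma$ has value $2$ on
$\sigma^\vee$ for all $\sigma\in\Sigma'$. Together with
$e:=\sum_{\Sigma'}e_\sigma$ and $f:=\sum_{\Sigma'}c_\sigma f_\sigma$, it
forms an $\mathfrak{sl}_2$-triple.

Let $M^\vee\subseteq\Gv$ be the Levi subgroup belonging to
$S^p\cup\bigcup_{\sigma\in\Sigma'}|\sigma|$. By Lemma~\ref{lem:support},
both $\varphi$ and $\varphi'$ map the triple into its Lie algebra. For
$\sigma\in\Sigma'$, the unique $\alpha\in|\sigma|\setminus S^p$ satisfies
$\bar\alpha^\vee=\sigma^\vee$. Indeed, the elements of $\sigma^\wedge$
restrict to multiples of $\bar\alpha^\vee$, and
$\pa\sigma{\alpha^\vee}=2$. So $h$ vanishes on the simple roots of $\Lv$
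and has value $2$ on the other simple roots of $M^\vee$. Its centralizer
in $M^\vee$ is therefore $\Lv$.

By Mal'cev's theorem \cite[Thm.~3.4.12]{CM93}, two
$\mathfrak{sl}_2$-triples with the same semisimple element are conjugate
under its centralizer. So there is $l\in\Lv$ such that
$\varphi'':=\Ad(l)\circ\varphi'$ agrees with $\varphi$ on $e$ and $f$.
Since $\Lv$ centralizes $\eta(\Av)$, the homomorphism $\varphi''$ still
extends $\eta$. Separating weights, we see that it agrees with $\varphi$
on $e_\sigma$ and $f_\sigma$ for all $\sigma\in\Sigma'$.

Now let $\sigma\notin\Sigma'$, and let $\beta\in\Phi$ satisfy
$\bar\beta^\vee=\sigma^\vee$. Then $\beta\in\Phi_{|\sigma|}^+$ and
$\pa\sigma{\beta^\vee}=2$. If $\sigma$ is a root, it has minimal length in
$\Phi_{|\sigma|}$, so $\beta=\sigma$. Otherwise $\sigma$ is of type
$\sD_2$. In both cases $\beta^\vee\in\sigma^\wedge$. Thus $\varphi''$ maps
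$e_\sigma$, and likewise $f_\sigma$, into $\fg_X^\wedge$.

Hence $\varphi''$ is adapted. By Theorem~\ref{thm:KS} it is conjugate to
$\varphi$ under $\Tv\subseteq\Lv$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be an affine spherical $G$-variety and $\varphi:\Gv_X\to\Gv$ an
adapted homomorphism. Then there is $l\in\Lv$ with
\[
\GN=l\,\varphi(\Gv_X)\,l^{-1}.
\]
The simple objects of $\mathbf Q(Z)$ are exactly the sheaves $\IC^\theta$
with $\theta\in\Gamma^+$, and \eqref{eq:intro} holds for all dominant
$\lambda$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:roots} and the isogeny theorem, $\eta$ extends to an
isogeny $\varphi':\Gv_X\to\GN$. Apply Proposition~\ref{prop:rigid} to it.
The other assertions follow from Theorem~\ref{thm:GN},
Lemma~\ref{lem:order} and Theorem~\ref{thm:all}.
\end{proof}

\begin{corollary}
Up to conjugation, $\GN$ depends only on $\Xi\otimes\QQ$ and $\Sigma$. In
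particular, it is independent of the curve $C$ and of the affine embedding
of $X^\circ$. It is centralized by a principal $\mathrm{SL}(2)$ of $\Lv$.
\end{corollary}

\begin{proof}
The images of adapted homomorphisms depend only on these data
\cite[Rem.~7.8]{KS17}. One of them is centralized by a principal
$\mathrm{SL}(2)$ of $\Lv$ \cite[Thm.~9.7, Prop.~9.10]{KS17}, and
conjugation by $\Lv$ preserves this property.
\end{proof}

\section{Concluding remarks}

Knop and Schalke prove their theorem for every \emph{weak spherical datum}
$\mathcal S=(\Xi,\Sigma,S^p)$, and hence for every $G$-variety. The group
$\GN$ exists only for affine spherical varieties. Nevertheless,
Theorem~\ref{thm:main} accounts for all of their subgroups.

\begin{corollary}\label{cor:wss}
For every weak spherical datum $\mathcal S$ there is an affine spherical
$(G\times\mathbb G_m)$-variety whose group
$\GN\subseteq\Gv\times\mathbb G_m$ has the following property. The image
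of every adapted homomorphism $\Gv_{\mathcal S}\to\Gv$ is conjugate to
$(\GN\cap\Gv)^\circ$.
\end{corollary}

\begin{proof}
By \cite[Lemma~5.8]{KS17} and the classification of homogeneous spherical
varieties \cite{Lun01,BP16}, there is such a variety $X'$ with datum
$(\Xi_0,\Sigma,S^p)$, where $\Xi_0$ has finite index in $\Xi$. Embed $X'$
equivariantly into a projective space, and let $X$ be the closure of the
affine cone over it. Its dense orbit is a $\mathbb G_m$-torsor over $X'$.
So $X$ has the same $\Sigma$ and $S^p$, and $\Xi(X)\cap\Lambda=\Xi(X')$.

By Theorem~\ref{thm:main}, a conjugate of $(\GN\cap\Gv)^\circ$ is a
reductive subgroup of $G^\wedge_{\mathcal S}$ with simple coroots $\Sigma$
and simple roots $\Sigma^\vee$. The cocharacters of its maximal torus span
$\Xi\otimes\QQ$. By the isogeny theorem it is the image of an adapted
homomorphism for $\mathcal S$. All of these are conjugate
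\cite[Thm.~7.10]{KS17}.
\end{proof}

Formula \eqref{eq:intro} gives total multiplicities. One expects the
individual perverse degrees to be the eigenvalues of the principal
$\mathrm{SL}(2)$ of $\Lv$ on the multiplicity spaces, as they are for
horospherical varieties \cite{GN09}. Theorem~\ref{thm:amp} is consistent
with this, but we have not proved the graded statement here.

\end{document}
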